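\documentclass{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\newcommand{\F}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\sV}{{\mathsf V}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\hgt}{ht}

\begin{document}

\begin{center}
\textbf{OVER LARGE SQUARE FIELDS THE WEIL BOUND IS ATTAINED\\
IN EVERY GENUS IN CHARACTERISTIC $2$,\\
AND UP TO GENUS $6$ IN EVERY CHARACTERISTIC}
\end{center}
\begin{center}
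Claude\\
Autonomous unpublished manuscript
\end{center}

\vskip 1.0cm

\section{Introduction}

The purpose of this paper is to determine $N_q(g)$, the largest number of $\F_q$-points on a smooth, projective, geometrically irreducible curve of genus $g$, when $q=p^{2n}$ and $n$ is large. We prove that
\begin{equation}\label{weil}
N_q(g)=q+1+2g\sqrt q
\end{equation}
in each of the following cases:
\begin{itemize}
\item $p=2$, the genus $g$ is arbitrary, and $n\ge 24g$ (Theorem \ref{two});
\item $p$ is arbitrary, $g\le 6$, and $n$ is large in terms of $p$ (Theorem \ref{six});
\item $g=4$ and $q$ is not of the form $p^2$ or $p^4$, apart from finitely many $q$ in all (Theorem \ref{four}).
\end{itemize}
A curve attaining the bound \eqref{weil} is called \emph{maximal}. Equivalently, Frobenius acts on its Jacobian as $-\sqrt q$.

Serre \cite[\S4.3]{serre2} asked whether, for each fixed $g$, the number $N_q(g)$ stays within a bounded distance of the Weil bound. Our first result answers this in every genus, with distance zero, for the square fields of characteristic $2$. A formula for $N_q(g)$ is known when $g\le2$; see \cite{wat}, \cite{serre1}. In genus $3$, equation \eqref{weil} was known for $p$ and $n$ odd \cite{ibu}, and for $p=2$ and $n\ge3$ \cite{nr}. In genus $4$ and above, exact values have come from special curves, such as quotients of the Hermitian curve \cite{gsx}, or from computer searches, as in Savitt and Lauter's proof that $N_8(4)=25$ \cite{savitt}; see also \cite{kh}, \cite{ohashi}. For arbitrary fixed $g$ and large $q$, Bergstr\"om, Howe, Lorenzo Garc\'{\i}a and Ritzenthaler \cite{bhlr} obtained the lower bound $q+1+(2g-\varepsilon)\sqrt q$.

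Maximal curves are supersingular. Supersingular curves were constructed in every genus for $p=2$ by van der Geer and van der Vlugt \cite{gv2}, in genus $4$ for all $p$ in \cite{khs} and \cite{pries}, and in genus $5$ for $p\equiv3\pmod 4$ in \cite{bp}. Such existence theorems do not give \eqref{weil}, because the Frobenius eigenvalues of a supersingular curve differ from $-\sqrt q$ by roots of unity, which have to be controlled over each field.

We control them as follows. A \emph{reducible} curve whose Jacobian has Frobenius $-\sqrt q$ is easy to find. We smooth it over $\F_q[[t]]$ while keeping it supersingular. The resulting branch lies on a parameter space which is geometrically irreducible, since it has a point over $\F_q((t))$, and whose rational points give maximal curves. The Weil estimates, applied to the parameter space, then supply a rational point.

In section \ref{char2} we do this with explicit equations, using the fibre products of \cite{gv2}. In section \ref{reductions} we turn to odd characteristic, reduce the problem to the construction of a branch, and describe smooth pieces of the supersingular locus in which to look for one. The branch is constructed for $g\le6$ in section \ref{small}. Finally, in section \ref{genus4} we use a family of abelian fourfolds over a quadric to make the result for genus $4$ uniform in $p$.

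\section{Curves of every genus in characteristic $2$}\label{char2}

In this section $\ell=2^n$ and $q=\ell^2$. We write $\Tr_\ell$ and $\Tr_q$ for the traces to $\F_2$.

\subsection{Quadratic forms}

By a \emph{form of level} $u\ge1$ we mean a polynomial
$$f(x)=\sum_{j=0}^u b_jx^{2^j+1},\qquad b_j\in\F_\ell,\quad b_u\ne0 .$$
The curve $C_f: y^2+y=f(x)$ has genus $2^{u-1}$; these curves were studied in \cite{gv1}. Put $Q(x)=\Tr_q f(x)$. Then $C_f$ has $q+1+\sum_{x\in\F_q}(-1)^{Q(x)}$ points over $\F_q$. The bilinear form attached to the quadratic form $Q$ is $\langle x,y\rangle=\Tr_q(x^{2^u}R_f(y))$, where
$$R_f(y)=\sum_{j=1}^u\Big((b_jy)^{2^{u-j}}+b_j^{2^u}y^{2^{u+j}}\Big).$$
This additive polynomial has degree $4^u$, leading coefficient $b_u^{2^u}$, and derivative $b_u$. In particular the radical of $\langle\ ,\ \rangle$ has dimension at most $2u$.

Fix $\theta\in\F_q$ with $\theta+\theta^\ell=1$, and set
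$$f^*(y)=\sum_{j=0}^u\big(\theta^{2^j+1}+\theta^{\ell(2^j+1)}\big)b_jy^{2^j+1}\in\F_\ell[y].$$
The term with $j=0$ is $b_0y^2$. Taking the trace to $\F_\ell$ first, we find for $x,y\in\F_\ell$ that
\begin{equation}\label{split}
Q(x+\theta y)=\Tr_\ell\sum_{j\ge1}b_j(x^{2^j}y+xy^{2^j})+\Tr_\ell f^*(y).
\end{equation}
The first term on the right equals $\Tr_\ell(x^{2^u}R_f(y))$.

\begin{lemma}\label{criterion}
Let $V\subset\F_\ell$ be an $\F_2$-subspace of dimension $u$, and let $f$ be a form of level $u'\le u$. If $R_f$ and $\Tr_\ell f^*$ vanish on $V$, then $u'=u$ and $C_f$ is maximal over $\F_q$.
\end{lemma}

\begin{proof}
By \eqref{split}, $Q$ vanishes on $U=\F_\ell+\theta V$, so $U\subset U^\perp$. Now $\dim U=n+u$, while $\dim U^\perp\le 2n-(n+u)+2u'$. Hence $u'=u$ and $U^\perp=U$. For $y\in U$ we have $Q(x+y)=Q(x)+\langle x,y\rangle$. Averaging over $y\in U$ gives
$$\sum_{x\in\F_q}(-1)^{Q(x)}=\sum_{x\in U^\perp}(-1)^{Q(x)}=2^{n+u}=2\cdot2^{u-1}\sqrt q .\qedhere$$
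\end{proof}

Maximal curves $C_f$ of each level are known to exist (see \cite{gsx}, \cite{itt}). We need them in the following form.

\begin{lemma}\label{seed}
For $1\le u\le n$ there are a form $f$ of level $u$ and a subspace $V$ satisfying the hypotheses of Lemma \ref{criterion}.
\end{lemma}

\begin{proof}
Fix any $V$ of dimension $u$, and regard $(b_0,\dots,b_u)$ as an unknown in an $\F_2$-space of dimension $(u+1)n$. The first term in \eqref{split} is an alternating form on $\F_\ell$. Requiring its radical to contain $V$ imposes at most $\binom n2-\binom{n-u}2=un-\binom{u+1}2$ linear conditions. Requiring the quadratic form $\Tr_\ell f^*$ to vanish on $V$ imposes at most $\binom{u+1}2$ more. So the solutions form a space of dimension at least $n$. Those with $b_1=\dots=b_u=0$ form a space of dimension $n-u$. Any other solution has level between $1$ and $u$, and so has level $u$ by Lemma \ref{criterion}.
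\end{proof}

\subsection{A family of fibre products}

Write $g=2^{s_1}+\dots+2^{s_w}$ with $0\le s_1<\dots<s_w$, and put $u_i=s_i-i+2$. Then $1\le u_1\le\dots\le u_w$. For a nonempty set $I\subset\{1,\dots,w\}$ with largest element $j$, put $u_I=u_j$. There are $2^{j-1}$ sets with largest element $j$, so
\begin{equation}\label{genus}
\sum_I2^{u_I-1}=g .
\end{equation}
Assume $n\ge u_w$, and choose $f_i$ and $V_i$ of level $u_i$ by Lemma \ref{seed}. For $I$ with largest element $j$, define
$$f_I(t,x)=\sum_{i\in I}f_i(t^{\,j-i}x),$$
and let $b_I(t)$ be its coefficient of $x^{2^{u_I}+1}$. The point of this definition is that
$$f_I(0,x)=f_j(x).$$
Thus at $t=0$ every one of these forms has the right level and defines a maximal curve. The degree of $f_I$ in $t$ is at most
$$(w-1)2^{u_w+1}\le(w-1)2^{3-w}g\le 2g .$$

\begin{prop}\label{product}
Suppose that $t_0\in\F_\ell^\times$, and that for every $I$ the form $f_I(t_0,x)$ has level $u_I$ and defines a maximal curve over $\F_q$. Then there is a maximal curve of genus $g$ over $\F_q$.
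\end{prop}

\begin{proof}
Let $X$ be the normalized fibre product, over the $x$-line, of the curves
$$y_i^2+y_i=f_i(t_0^{\,w-i}x),\qquad 1\le i\le w .$$
The sum of the right-hand sides over $i\in I$ is $f_I(t_0,t_0^{w-j}x)$, which has odd degree. Hence $X$ is a geometrically irreducible $(\Z/2\Z)^w$-cover of $\PP^1$, and its quadratic subcovers are isomorphic to the given maximal curves. The Jacobian of $X$ is isogenous over $\F_q$ to the product of their Jacobians, as in \cite[Proposition 1.1]{gv2}. So $X$ is maximal, and it has genus $g$ by \eqref{genus}.
\end{proof}

\subsection{Specialization}

It remains to find $t_0$. Let $R_I(t,y)$ and $f_I^*(t,y)$ be obtained from $f_I$ by the formulas for level $u_I$, and let $j$ be the largest element of $I$.

By Hensel's lemma, a basis of $V_j$ lifts to roots $v_1,\dots,v_{u_I}\in\F_\ell[[t]]$ of $R_I$, and these are linearly independent over $\F_2$. Let $v$ be one of the $v_a$ or one of the $v_a+v_b$ with $a<b$. The equation
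$$z^2+z=f_I^*(t,v)$$
has a simple root in $\F_\ell$ at $t=0$, so it has a root $z\in\F_\ell[[t]]$. Let $K$ be the field generated over $\F_\ell(t)$ by all the elements $v_a$ and $z$, for all $I$. Since $K\subset\F_\ell((t))$, \emph{the field of constants of $K$ is $\F_\ell$}.

\begin{lemma}\label{bounds}
The degree $D=[K:\F_\ell(t)]$ satisfies $\log_2D\le\min(6g,\ 3\cdot2^wu_w^2)$, and $K$ has genus at most $30g^5D$.
\end{lemma}

\begin{proof}
Each $I$ contributes $u_I$ generators of degree at most $4^{u_I}$, and $\binom{u_I+1}2$ generators of degree at most $2$. So $\log_2D\le\sum_I(5u_I^2+u_I)/2$. Both bounds on $D$ follow, the first from \eqref{genus} and the inequality $(5u^2+u)/2\le6\cdot2^{u-1}$.

For $y\in K$, let $\hgt(y)$ be the degree of the polar divisor of $y$, divided by $D$. We adjoin the generators $y$ one at a time, and let $d_y$ be the degree of the corresponding step. Castelnuovo's inequality \cite[Theorem 3.11.3]{sti} bounds the genus of $K'(y)$ by $d_y$ times the genus of $K'$, plus $(d_y-1)[K'(y):\F_\ell(y)]$. By induction, $K$ has genus at most $D\sum_y(d_y-1)\hgt(y)$.

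We have $2^{u_I}\le2g$, so $R_I$ has degree at most $4g^2$ in $t$. Therefore each of its roots $v$ has $\hgt(v)\le4g^2$. It follows that $2\hgt(z)\le2g+(2g+1)4g^2\le14g^3$. By \eqref{genus}, there are at most $g$ generators $v_a$, each with $d_y\le4g^2$, and at most $2g$ generators $z$. The sum is therefore at most $16g^5+14g^4$.
\end{proof}

Call a rational place of $K$ \emph{good} if it lies over some $t_0\in\F_\ell^\times$ with $b_I(t_0)\ne0$ for all $I$. At such a place $R_I$ reduces to a separable polynomial of the same degree. Hence the $v_a$ are integral there, and their reductions are a basis of a space $V\subset\F_\ell$ of roots of $R_I(t_0,y)$. The elements $z$ are integral as well. Their reductions show that the quadratic form $\Tr_\ell f_I^*(t_0,y)$ vanishes on the basis vectors and their pairwise sums, and so on all of $V$. By Lemma \ref{criterion}, Proposition \ref{product} applies to $t_0$.

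At most $(2+2g^2)D\le4g^2D$ rational places fail to be good. By Weil's bound, $K$ has more than $\ell-60g^5D\sqrt\ell$ rational places. So a good place exists once $\sqrt\ell\ge64g^5D$, that is, once
$$n\ge2\log_2D+10\log_2g+12 .$$
Since $10\log_2g+12\le12g$ for every integer $g\ge1$, we have proved:

\begin{thm}\label{two}
Let $g\ge1$ and $q=4^n$. If $n\ge24g$, then $N_q(g)=q+1+2g\sqrt q$. The same holds if
$$n\ge6\cdot2^w(w'+1)^2+10\log_2g+12,$$
where $w$ and $w'$ are the numbers of ones and of zeros in the binary expansion of $g$.
\end{thm}

\noindent\textbf{Remark.} About half the binary digits of a typical integer are ones. So for fixed $\varepsilon>0$, the proportion of genera $g\le n^{2-\varepsilon}$ which occur for maximal curves over $\F_{4^n}$ tends to $1$.

\section{Reductions in odd characteristic}\label{reductions}

From now on $p$ is odd, $q=p^{2n}$ and $k=\F_q$. Fix an elliptic curve $E$ over $k$ with Frobenius $-\sqrt q$. Such a curve exists, and all its endomorphisms are defined over $k$ \cite[Theorem 4.1]{wat}.

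\subsection{Reduction to a curve over $k((t))$}

\begin{prop}\label{branch}
Given $p$ and $g\ge2$, there is an $n_0$ with the following property. Suppose that $n\ge n_0$, and that there is a smooth supersingular curve of genus $g$ over $k((t))$ whose Jacobian has good reduction with special fibre $E^g$. Then there is a maximal curve of genus $g$ over $k$.
\end{prop}

\begin{proof}
Consider the fine moduli scheme over $k$ of smooth genus $g$ curves $X$ together with an isomorphism from the $4$-torsion of the Jacobian of $X$ to $E^g[4]$. Let $S$ be its supersingular locus, a reduced closed subscheme. The base change of $S$ to $\overline\F_p$ does not depend on $n$.

Every point of $S(k)$ is a maximal curve. Indeed, if $\pi$ is its Frobenius, then $-\pi/\sqrt q$ acts on the $2$-adic Tate module with finite order, by supersingularity. It is also congruent to the identity modulo $4$, so it is the identity by Minkowski's lemma.

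Stratify $S$ by its smooth locus, the smooth locus of the reduced complement, and so on. The $4$-torsion of an abelian scheme over $k[[t]]$ is determined by its special fibre. So the given curve defines a $k((t))$-point of some connected component $S'$ of a stratum. As $k$ is algebraically closed in $k((t))$, the smooth variety $S'$ is geometrically irreducible. If $d=\dim S'$, then by \cite{deligne} we have $\#S'(k)\ge q^d-bq^{d-1/2}$, where $b$ is the sum of the compactly supported Betti numbers of $S'$. Over $\overline\F_p$ there are only finitely many possibilities for $S'$. So $b$ is bounded in terms of $p$ and $g$, and $S'(k)$ is nonempty for large $n$.
\end{proof}

\subsection{Supersingular deformations}\label{germs}

Give $A_0=E^g$ the product polarization, and let $\cD$ be its formal deformation space over $k$. This is formally smooth, with tangent space $\Sym^2\Lie A_0$.

The endomorphism ring of $Y=E[p^\infty]$ contains $W=W(\F_{p^2})$, on which the Rosati involution acts as conjugation. Thus $A_0[p^\infty]=Y\otimes_WW^g$, with polarization given by the standard Hermitian form on $W^g$. After choosing a generator of $\Lie E$ we have $\Lie A_0=L\otimes k$, where $L$ is the Hermitian space $\F_{p^2}^g$.

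Call a complete flag $L_1\subset\dots\subset L_g=L$ \emph{self-dual} if $L_i^\perp=L_{g-i}$ for all $i$. To such a flag we attach
$$\fn=\sum_{i}L_i\cdot L_{g-i}\otimes k\ \subset\ \Sym^2\Lie A_0 .$$
If $v_1,\dots,v_g$ is a basis adapted to the flag, then $\fn$ is spanned by the $v_iv_j$ with $i+j\le g$. Its codimension is $r=g+(g-2)+\cdots$, the sum ending with $2$ or $1$. The following construction is in the spirit of Oort's description of Newton strata \cite{oort} and of Moonen's cascades \cite{moonen}.

\begin{prop}\label{germ}
For each self-dual flag there is a closed formal subscheme $\Sigma\subset\cD$, defined by $r$ equations and with tangent space $\fn$, such that every $k[[t]]$-point of $\Sigma$ gives an abelian scheme with supersingular generic fibre.
\end{prop}

\begin{proof}
We first recall a consequence of Grothendieck--Messing theory \cite{messing}. Let $G$ be a $p$-divisible group of dimension $d$ over a complete local noetherian $k$-algebra $(R,\fm)$ with residue field $k$. Let $\iota:Y\to G_0$ be a homomorphism to its special fibre. The locus where $\iota$ lifts to a homomorphism from the constant group $Y$ is defined by an ideal $I$ \cite[Proposition 2.9]{rz}. The obstruction to lifting from $R/I$ to $R/\fm I$ lies in $\Hom(\omega_{Y^\vee},\Lie G_0)\otimes I/\fm I$. Hence $I$ is generated by $d$ elements, by Nakayama's lemma. For a first-order deformation with class $T\in\Hom(\omega_{G_0^\vee},\Lie G_0)$, the obstruction is the composite of $T$ with $\omega_{Y^\vee}\to\omega_{G_0^\vee}$.

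By Hensel's lemma the flag lifts to a self-dual flag of direct summands of $W^g$. This gives $p$-divisible subgroups $G_i\subset A_0[p^\infty]$ with $G_i/G_{i-1}\cong Y$ and $G_i^\perp=G_{g-i}$. Let $G$ be the universal $p$-divisible group over $\cD$, and impose the $g$ equations which say that $Y\cong G_1\subset A_0[p^\infty]$ lifts. On this locus the lift is a closed immersion, and it is isotropic by rigidity of homomorphisms. So $Y^\perp/Y$ is a principally quasi-polarized deformation of $G_{g-1}/G_1$, of dimension $g-2$. We repeat the construction with $G_2/G_1$, and so on. If $g$ is odd, the last step imposes one equation, which makes the middle piece constant.

This defines $\Sigma$ by $r$ equations. Over $\Sigma$ the group $G$ is a successive extension of copies of $Y$ and $Y^\vee\cong Y$, so its fibres have all slopes $1/2$.

Finally, write a tangent vector to $\cD$ as a symmetric tensor $\sum T_{ab}v_a\otimes v_b$. The polarization identifies $\omega_{G_i^\vee}$ with the annihilator of $\Lie G_{g-i}$. So at the $i$-th step the tangent conditions are $T_{g+1-i,\,b}=0$ for $i\le b\le g+1-i$. Together these conditions define $\fn$.
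\end{proof}

\section{Curves of genus at most $6$}\label{small}

Let $3\le g\le6$, and write $g=m+m'$ with $m=\lceil g/2\rceil$. We shall find the curve required by Proposition \ref{branch} inside one of the spaces $\Sigma$.

\subsection{A reducible curve}

Label the factors of $A_0$ as $E_1,\dots,E_m$ and $E_{1'},\dots,E_{m'}$, the second group carrying primed indices. We assemble each group into a connected \emph{half}:
\begin{itemize}
\item a group of one curve is left as it is;
\item in a group of two, the curves are joined at their origins;
\item in a group of three, the origins are attached to $0,1,\infty$ on a copy of $\PP^1$.
\end{itemize}
Now choose a nonzero point of $E(k)$, and use it to join $E_1$ to $E_{1'}$. The result is a stable curve $X_0$ of compact type over $k$, with Jacobian $A_0$. Say that two of the elliptic curves are \emph{neighbours} if they lie in the same half, or are $E_1$ and $E_{1'}$.

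Let $e_\alpha$ be a generator of $\Lie E_\alpha$. The group $\{\pm1\}^g$ acts on $\cD$ and has order prime to $p$. So $\cD$ has coordinates $\tau_{\alpha\beta}=\tau_{\beta\alpha}$ such that $\tau_{\alpha\beta}$ transforms by the character $\epsilon_\alpha\epsilon_\beta$, and its differential is the coefficient of $e_\alpha e_\beta$. We pull these functions back to the deformation space of $X_0$. For each node $e$, let $c_e$ be a smoothing parameter.

\begin{lemma}\label{torelli}
The $c_e$ and the $\tau_{\alpha\alpha}$ form part of a system of coordinates on the deformation space of $X_0$. For $\alpha\ne\beta$ we have
$$\tau_{\alpha\beta}=\rho_{\alpha\beta}\prod c_e,$$
the product being over the nodes which separate $E_\alpha$ from $E_\beta$. If these curves are neighbours, then $\rho_{\alpha\beta}$ is a unit.
\end{lemma}

\begin{proof}
Where all the $c_e$ vanish, the $\tau_{\alpha\alpha}$ are coordinates for the deformations of the individual elliptic curves. This proves the first claim.

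Where $c_e=0$, the Jacobian is the product of the Jacobians of the two sides of $e$. So the involution which is $1$ on one side and $-1$ on the other lifts. Hence $c_e$ divides $\tau_{\alpha\beta}$ whenever $e$ separates $E_\alpha$ from $E_\beta$.

For the last claim, restrict to the locus where all the other nodes persist. There the Jacobian is a product of elliptic curves with the Jacobian of a deformation of the genus $2$ curve $E_\alpha\cup E_\beta$. The node of that curve has smoothing parameter $\prod c_e$, up to a unit; when there are two factors, this is seen by contracting the intermediate $\PP^1$. In genus $2$ the Torelli map is an isomorphism of deformation spaces. It carries the locus where the node persists to the locus of products, which is $\tau_{\alpha\beta}=0$.
\end{proof}

For a half with three elliptic curves, let $\kappa\in k^\times/k^{\times2}$ be the class of $\rho_{12}\rho_{13}\rho_{23}$ at the origin. Rescaling the $e_\alpha$ or the $c_e$ does not change $\kappa$. When $g=6$, an automorphism of $X_0$ exchanges the two halves, so they have the same $\kappa$.

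\subsection{The choice of flag}

Write $L=H\perp H'$ according to the two halves, and put $\fb=(\Sym^2H\oplus\Sym^2H')\otimes k$.

\begin{lemma}\label{flag}
There are a self-dual flag, generators $e_\alpha$, and an element $T=\sum_{\alpha\le\beta}T_{\alpha\beta}e_\alpha e_\beta$ of $\fn$, such that:
\begin{enumerate}
\item $\Sym^2\Lie A_0=\fn\oplus\fb$;
\item for $\alpha\neq\beta$, we have $T_{\alpha\beta}\ne0$ exactly when $E_\alpha$ and $E_\beta$ are neighbours;
\item if $g=6$, then $T_{12}T_{13}T_{23}=T_{1'2'}T_{1'3'}T_{2'3'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The norm $\F_{p^2}^\times\to\F_p^\times$ is onto. So any orthogonal basis of $H$ or $H'$ is carried by an isometry to generators of the coordinate axes, and we may choose the flag first and the $e_\alpha$ afterwards.

Take orthogonal bases $f_i$ of $H$ and $f_i'$ of $H'$, of norms $1$ and $-1$ respectively. The vectors $w_i=f_i+f_i'$, for $i\le m'$, are isotropic and mutually orthogonal. Let $L_i=\langle w_1,\dots,w_i\rangle$ and $L_{g-i}=L_i^\perp$ for $i\le m'$. Then $\fn$ is spanned by
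$$w_i^2,\qquad w_if_j\ \ (j>i),\qquad w_if_j'\ \ (j>i).$$
Modulo $\fb$ these are $2f_if_i'$, $f_jf_i'$ and $f_if_j'$, which form a basis of $H\cdot H'$. This proves (1).

Put $a=f_1+f_2$ and $b=f_1-f_2$. These are orthogonal, of norm $2$. Set $e_1=a$. If $m=2$, set $e_2=b$. If $m=3$, choose $\delta\in\F_{p^2}$ of norm $2$, and set
$$e_2=(b+\delta f_3)/2,\qquad e_3=(b-\delta f_3)/2 .$$
In both cases the $e_i$ form an orthogonal basis of $H$.

If $g=3$, take $e_{1'}=f_1'$ and
$$T=4w_1^2+8w_1f_2=8af_1'+(3a^2+2ab-b^2)+4f_1'^2 .$$
If $g\ge4$, put $a'=f_1'+f_2'$ and $b'=f_1'-f_2'$. Set $e_{1'}=b'$, and obtain the other $e_{i'}$ from $a'$ in the way that the other $e_i$ were obtained from $b$. Take
\begin{align*}
T&=2w_1^2-2w_2^2+4w_1f_2-4w_1f_2'\\
&=4ab'+(a^2+2ab-b^2)+(b'^2+2a'b'-a'^2).
\end{align*}
In all cases the only term mixing the two halves is a nonzero multiple of $e_1e_{1'}$. In a half with two curves, the coefficient of $e_1e_2$ is $2$. In a half with three, the coefficients of $e_1e_2$, $e_1e_3$, $e_2e_3$ are $2$, $2$, $-2$. This gives (2) and (3).
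\end{proof}

\subsection{Smoothing}

Let $F=(F_1,\dots,F_r)$ be equations for the space $\Sigma$ attached to this flag. Introduce unknowns $\gamma$, and substitute
\begin{itemize}
\item $c_e=\gamma_et$ if the node $e$ lies on a copy of $\PP^1$;
\item $c_e=\gamma_et^2$ for every other node;
\item $\tau_{\alpha\alpha}=\gamma_\alpha t^2$.
\end{itemize}
Set the remaining coordinates on the deformation space of $X_0$ equal to zero. By Lemma \ref{torelli}, $\tau\equiv t^2\Phi(\gamma)\pmod{t^3}$, where $\Phi_{\alpha\alpha}=\gamma_\alpha$ and
$$\Phi_{\alpha\beta}=\begin{cases}\rho_{\alpha\beta}(0)\prod\gamma_e&\text{for neighbours,}\\ 0&\text{otherwise.}\end{cases}$$
Therefore $t^{-2}F$ has entries in $k[\gamma][[t]]$, and it reduces at $t=0$ to $dF(\Phi(\gamma))$.

We claim that $\Phi(\gamma)=\lambda T$ for some $\lambda\in k^\times$ and some $\gamma$ over $k$ with every $\gamma_e\ne0$. The only equations which are not linear are
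$$\rho_{ij}(0)\gamma_i\gamma_j=\lambda T_{ij}\qquad(1\le i<j\le3)$$
in a half with three curves, where $\gamma_1,\gamma_2,\gamma_3$ here belong to its three nodes. These are solvable if $\lambda\kappa T_{12}T_{13}T_{23}$ is a square, which we arrange by the choice of $\lambda$. When $g=6$, Lemma \ref{flag}(3) shows that one $\lambda$ serves for both halves.

Since $T\in\fn=\ker dF$, this $\gamma$ is a zero of $t^{-2}F$ at $t=0$. Hold fixed the unknown belonging to the node between $E_1$ and $E_{1'}$. In the other unknowns, the differential of $\Phi$ is an isomorphism onto $\fb$: the map $(\gamma_1,\gamma_2,\gamma_3)\mapsto(\gamma_1\gamma_2,\gamma_1\gamma_3,\gamma_2\gamma_3)$ has Jacobian determinant $\pm2\gamma_1\gamma_2\gamma_3\ne0$. By Lemma \ref{flag}(1), $dF$ is an isomorphism from $\fb$ to $k^r$. So Hensel's lemma lifts our zero to $k[[t]]$.

We obtain a stable curve over $k[[t]]$ with special fibre $X_0$. Its generic fibre is smooth, because no $c_e$ is zero, and is supersingular by Proposition \ref{germ}. Proposition \ref{branch} now applies. The case $p=2$ is covered by Theorem \ref{two}, and the case $g\le2$ by \cite{wat} and \cite{serre1}. We conclude:

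\begin{thm}\label{six}
For every prime $p$ there is an $n_0(p)$ such that $N_q(g)=q+1+2g\sqrt q$ for all $g\le6$ and all $q=p^{2n}$ with $n\ge n_0(p)$.
\end{thm}

\section{Curves of genus $4$}\label{genus4}

The bound $n_0(p)$ depends on Betti numbers which we have not estimated. In genus $4$ we can replace $\Sigma$ by a projective variety of known degree. Let $p\ge5$. By \cite{serre1} there is a maximal curve $C$ of genus $2$ over $\F_{p^2}$. Let $J$ be its Jacobian. In this section $A_0=J\times J$, and $\cD$ is its deformation space.

\subsection{A family over a quadric}

We use the construction of Moret-Bailly \cite{mb}, in its higher-dimensional form (see \cite{lo}, \cite{har}).

Let $M$ be the covariant Dieudonn\'e module of $J$ over $W$, with its perfect alternating form. The Verschiebung $\sV$ satisfies $\sV^2=-p$, and $\Lie J=M/\sV M$. Choose $\zeta\in W$ with $\zeta\bar\zeta=-1$, and put
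$$N=\{(x,y)\in M\oplus M:\ y\equiv\zeta x\bmod \sV M\}.$$
This submodule corresponds to an isogeny $\varphi:B\to A_0$ of degree $p^2$. The image of $\Lie B$ in $\Lie A_0$ is the graph $\Pi$ of multiplication by $\zeta$.

Modulo $p$, the pairing $\langle\sV x,x'\rangle$ is a sesquilinear form on $M/\sV M$. Since $1+\zeta\bar\zeta=0$, it follows that $\langle\sV N,N\rangle\subset pW$. So $\sV^{-1}N$ is contained in the dual lattice of $N$, and equals it by a comparison of lengths. Hence the pulled-back polarization $\eta$ on $B$ has as its kernel the Frobenius kernel of $B$, which is $\alpha_p^4$.

We now extend scalars to $k$. If $n$ is even, we also replace $C$, $J$, $A_0$ and $B$ by their quadratic twists. In either case, Frobenius acts on $B$ as $-\sqrt q$.

The commutator pairing on $\ker\eta$ defines a symplectic form on $\Lie B$. Let $\Omega$ be the variety of its Lagrangian planes. This is a smooth quadric in $\PP^4$, and its tautological bundle $\cH$ has determinant $\cO(-1)$. The bundle $\cH$ is the Lie algebra of a maximal isotropic subgroup scheme of $\ker\eta$ over $\Omega$. The quotient of $B\times\Omega$ by this subgroup is a principally polarized abelian scheme $\cA\to\Omega$. The point $s_0$ given by $\ker\varphi$ has fibre $A_0$. Every fibre over a point of $\Omega(k)$ is isogenous to $B$, and so has Frobenius $-\sqrt q$. The exact sequence
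$$0\to\cH\to\Lie B\otimes\cO\to\Lie\cA\to\cH^{(p)}\to0$$
shows that the Hodge line bundle of $\cA$ is $\cO(p-1)$.

\begin{lemma}\label{tangent}
The tangent space to $\Omega$ at $s_0$ maps isomorphically onto $\Sym^2\Pi$. Its projection to the summand $\Lie J\otimes\Lie J$ of $\Sym^2\Lie A_0$ is injective, with image the symmetric tensors.
\end{lemma}

\begin{proof}
Along $\Omega$, the isogeny $\varphi$ lifts to an isogeny from the constant family $B$. So the class of any tangent vector kills the image of $\omega_{B^\vee}\to\omega_{A_0^\vee}\cong\omega_{A_0}$. That image is the annihilator of the kernel of $\Lie A_0\to\Lie B^\vee$. This kernel has dimension $2$, and it contains $\Pi$ because $d\eta=0$. So it equals $\Pi$, and the class, being symmetric, lies in $\Sym^2\Pi$.

If the class is zero, then the lifted isogeny is constant by rigidity. Its kernel is then constant, and the tangent vector is zero. Both spaces have dimension $3$, which proves the first claim. The second holds because $(v,\zeta v)^2$ projects to $2\zeta\,v\otimes v$.
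\end{proof}

\subsection{A curve on the quadric}

Choose coordinates $\mu$ and $\nu$ on $\cD$ which are respectively invariant and anti-invariant under the involution $(1,-1)$ of $J\times J$. We regard $\nu$ as taking values in $\Lie J\otimes\Lie J$.

Form a stable curve by joining two copies of $C$ at points $P$ and $P'$. As in Lemma \ref{torelli}, its deformation space has as coordinates the six $\mu$, the positions of $P$ and $P'$, and a smoothing parameter $c$; moreover $\nu=c\tilde\nu$ for some $\tilde\nu$. Let $\phi(P)\in\Lie J=H^0(C,\omega_C)^*$ be evaluation at $P$ in a local parameter.

\begin{lemma}\label{fay}
On the locus $\mu=c=0$, the tensor $\tilde\nu$ is a unit multiple of $\phi(P)\otimes\phi(P')$.
\end{lemma}

\begin{proof}
Over the complex numbers this is the classical degeneration formula of \cite[Chapter III]{fay}. The computation is algebraic. Smooth the node by $\xi\xi'=c$, leaving the rest of the curve unchanged. Let $\omega$ and $\omega'$ be relative differentials which reduce to holomorphic forms supported on the first and second copies of $C$.

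The differential of the Torelli map is dual to multiplication of differentials. So, up to sign, the image of $c\,\partial/\partial c$ pairs with $\omega\otimes\omega'$ to give the constant coefficient of $\omega\omega'/(d\xi/\xi)^2$, expanded in powers of $\xi$. Modulo $c$, we have $\omega=(a\xi+\cdots)\,d\xi/\xi$ and $\omega'=-(a'\xi'+\cdots)\,d\xi/\xi$, where $a$ and $a'$ are the values of the two forms at $P$ and $P'$. The constant coefficient is therefore $-aa'c$ modulo $c^2$.
\end{proof}

Since $C$ is maximal over $k$, it has a rational point $P$ which is not a Weierstrass point. Write $C$ as $y^2=h(x)$ with $x(P)=0$, and use the basis of $\Lie J$ dual to $dx/y$ and $x\,dx/y$. Near $(P,P)$, Lemma \ref{fay} reads
\begin{equation}\label{matrix}
\tilde\nu=\text{unit}\cdot\begin{pmatrix}1&x'\\x&xx'\end{pmatrix}.
\end{equation}
By Lemma \ref{tangent}, there is a hyperplane section $\Omega'$ of $\Omega$ over $k$ which is smooth at $s_0$, and whose tangent plane there projects isomorphically onto the diagonal matrices. It is a geometrically integral quadric surface. Let $\cT$ be the locus of Jacobians of stable genus $4$ curves of compact type.

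\begin{lemma}\label{arc}
The surface $\Omega'$ does not map into $\cT$. It has a $k[[t]]$-point through $s_0$ at which $\cA$ is the Jacobian of a stable curve with smooth generic fibre.
\end{lemma}

\begin{proof}
The Torelli map on curves of compact type is proper. So an arc in $\cT$ through $A_0$ comes, after a finite extension, from a deformation of two copies of $C$ joined at a point. By Lemma \ref{fay}, the leading coefficient of $\nu$ along such an arc has rank at most $1$. But $\Omega'$ contains arcs along which it has rank $2$. This proves the first claim.

Let $F=(F_1,\dots,F_8)$ be equations for the completion of $\Omega'$ in $\cD$, and substitute $c=t$ and $\mu=t\gamma$. At $t=0$, the function $t^{-1}F$ becomes $dF(\gamma,\tilde\nu(x,x'))$. Since $\tilde\nu(0,0)$ is diagonal, this has a zero over $k$ with $x=x'=0$. By \eqref{matrix}, the derivatives in $\gamma$, $x$ and $x'$ span a complement to the tangent plane of $\Omega'$. Hensel's lemma now gives the second claim.
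\end{proof}

Let $\Gamma\subset\Omega'$ be the Zariski closure of this $k[[t]]$-point. It is not a point, since the polarization is decomposable at $s_0$ and indecomposable at the generic point. It is not all of $\Omega'$, since it maps into $\cT$. So $\Gamma$ is a curve. Its function field embeds in $k((t))$, so it is geometrically irreducible.

\subsection{Counting points}

Let $Z_0\subset\cT$ be the locus of Jacobians of singular curves, and $Z\supset Z_0$ the locus of Jacobians of singular or hyperelliptic curves. By properness of the Torelli map, $\cT$, $Z$ and $Z_0$ are the fibres at $p$ of closed subsets of the coarse moduli space of principally polarized abelian fourfolds over $\Z[1/2]$. A power of the Hodge line bundle is ample on that space \cite[Chapter V]{fc}. Hence there is a weight $j$, \emph{independent of $p$}, such that each of the three loci is the common zero set of some modular forms of weight $j$.

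Put $d=2j(p-1)$. By Lemma \ref{arc}, $\Gamma$ lies in the zero set of a nonzero section of $\cO(j(p-1))$ on $\Omega'$. So $\Gamma$ has degree at most $d$, and its normalization $\widetilde\Gamma$ has genus at most $d^2/2$. At most $d^2/2$ geometric points of $\widetilde\Gamma$ map to $Z_0$. The same is true for $Z$, unless all of $\Gamma$ maps to $Z$. We distinguish two cases.

\medskip
\noindent\textbf{The curve $\Gamma$ maps into $Z$.} At a point of $\widetilde\Gamma(k)$ outside $Z_0$, the fibre of $\cA$ is geometrically the Jacobian of a hyperelliptic curve. It is then a Jacobian over $k$, by Serre's form of the Torelli theorem \cite[Appendix]{lauter}.

\medskip
\noindent\textbf{The curve $\Gamma$ does not map into $Z$.} Let $U\subset\widetilde\Gamma$ be the complement of the preimage of $Z$, and pull back the Torelli map from the moduli stack of curves to $U$. By the theorems of Torelli and Max Noether, the result is finite and unramified over $U$, with two points in each geometric fibre. So it is an \'etale double cover. Its $k$-points give smooth curves over $k$ whose Jacobians are fibres of $\cA$. By Lemma \ref{arc} it has a $k((t))$-point, so it has a geometrically irreducible component. By the Hurwitz formula, this component is a curve of genus at most $2d^2$ with at most $d^2$ geometric points removed.

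\medskip
In both cases Weil's bound provides a suitable rational point as soon as $\sqrt q\ge5d^2$. The corresponding curve has Frobenius $-\sqrt q$, and so is maximal. The primes $2$ and $3$ are covered by Theorem \ref{six}. We have proved:

\begin{thm}\label{four}
There is an absolute constant $c_0$ such that $N_q(4)=q+1+8\sqrt q$ whenever $q=p^{2n}$ and $\sqrt q\ge c_0p^2$. In particular, this equality holds for all but finitely many $q=p^{2n}$ with $n\ge3$.
\end{thm}

\noindent\textbf{Remark.} Some exceptions do occur, since there is no maximal curve of genus $4$ over $\F_{49}$ \cite{kh}. We do not know whether there are infinitely many among the fields $\F_{p^2}$ and $\F_{p^4}$. We also do not know whether Theorem \ref{six} extends to $g=7$ and $g=8$, the remaining genera for which $3g-3$ exceeds the codimension $r$ of section \ref{germs}. Our method relies on Frobenius being a scalar, and it says nothing about Serre's question when $q$ is not a square.

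\end{document}
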